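\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Hq}{\mathbb H}
\newcommand{\HH}{\mathbf H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\nV}{\nabla_{\mathbb V}}
\newcommand{\nH}{\nabla_{\mathbb H}}
\newcommand{\DV}{\Delta_{\mathbb V}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}

\title{The Finsler minimal entropy conjecture near locally symmetric metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Besson, Courtois and Gallot conjectured that their minimal entropy theorem extends to Finsler metrics. For reversible metrics and the Busemann--Hausdorff volume, we prove this in a neighborhood of every closed real hyperbolic manifold of dimension at least $3$, complex hyperbolic manifold of complex dimension at least $3$, and quaternionic hyperbolic manifold of quaternionic dimension at least $4$. The inequality comes with a quadratic stability estimate, which settles the equality case. On these manifolds, the conjecture therefore holds on an open set of reversible Finsler metrics containing all Riemannian metrics.
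\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $M^n$ be a closed connected manifold. A \emph{reversible Finsler metric} is a function $F:TM\to[0,\infty)$, smooth off the zero section, such that $F(tv)=|t|F(v)$ and $F^2$ has positive definite fiberwise Hessian. Its \emph{volume entropy} $h(F)$ is the exponential growth rate of balls in the universal cover. Its \emph{Busemann--Hausdorff volume} $\Vol(F)$ is the $n$-dimensional Hausdorff measure of $(M,d_F)$. In terms of any Riemannian metric $g_0$,
\begin{equation}\label{eq:vol}
\Vol(F)=\int_M\Big(\int_{S_xM}F(v)^{-n}\,dv\Big)^{-1}d\mathrm{vol}_{g_0}(x),
\end{equation}
where $SM$ is the unit tangent bundle of $g_0$ and $dv$ is the uniform probability measure on $S_xM$. The quantity
$$\E(F):=h(F)^n\Vol(F)$$
is invariant under diffeomorphisms and rescalings. We identify a Riemannian metric with its norm, and call two metrics \emph{homothetic} if they are isometric after rescaling.

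If $n\geq3$ and $g_0$ is locally symmetric with negative curvature, the theorem of Besson, Courtois and Gallot \cite{BCG95} states that $\E(g)\geq\E(g_0)$ for all Riemannian $g$, with equality only when $g$ is homothetic to $g_0$. The extension to Finsler metrics was proposed in \cite{BCG96}. We use the formulation recorded in \cite[Section 1]{ABC}.

\begin{conj}[Besson--Courtois--Gallot]\label{conj}
Let $(M^n,g_0)$ be closed, locally symmetric and negatively curved, with $n\geq 3$. Every reversible Finsler metric $F$ on $M$ satisfies $\E(F)\geq\E(g_0)$, with equality if and only if $F$ is homothetic to $g_0$.
\end{conj}

Reversibility is necessary. Adding a small exact form $d\chi$ to $g_0$ leaves the entropy unchanged and multiplies the density in \eqref{eq:vol} by $(1-|d\chi|^2)^{(n+1)/2}$.

We prove Conjecture \ref{conj} near $g_0$ when the universal cover of $(M,g_0)$ is, up to scale, one of
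\begin{equation}\label{eq:list}
\R\HH^d\ (d\geq3),\qquad \C\HH^d\ (d\geq3),\qquad \Hq\HH^d\ (d\geq4).
\end{equation}

\begin{theo}[Local minimal entropy rigidity]\label{main}
Let $(M^n,g_0)$ be a closed manifold covered by one of the spaces \eqref{eq:list}. There are $N=N(n)$ and $\epsilon>0$ such that every reversible Finsler metric $F$ with $\|F-1\|_{C^N(SM)}<\epsilon$ satisfies
$$h(F)^n\Vol(F)\geq h(g_0)^n\Vol(g_0).$$
Equality holds if and only if $F$ is Riemannian and homothetic to $g_0$.
\end{theo}

The list \eqref{eq:list} contains all negatively curved symmetric spaces of dimension at least $3$ except four: $\C\HH^2$, $\Hq\HH^2$, $\Hq\HH^3$ and $\mathbb O\HH^2$. We do not settle these four cases (see Remark \ref{rem:four}), and we do not prove the conjecture for general $F$.

\subsection{Existing results}
The Riemannian theory starts with Katok's theorem for surfaces \cite{Ka}. In higher dimensions, local results \cite{BCG91} preceded the global theorem of \cite{BCG95}. The second derivative of the entropy along Riemannian deformations was studied by Pollicott \cite{Pol} and Flaminio \cite{Fla}.

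Verovic \cite{Ve} showed that $g_0$ is a critical point of the normalized entropy among Finsler metrics, and that the analogous minimality statement is false in higher rank. Boland and Newberger \cite{BN} adapted the barycenter method to metrics of negative flag curvature. They obtained $e(F)\,\E(F)\geq\E(g_0)$, where the eccentricity factor $e(F)$ is strictly larger than $1$ unless $F$ is Riemannian. Adeboye, Bray and Constantine \cite{ABC} proved a similar bound for Hilbert geometries. Abbondandolo, Alves, Sa\u glam and Schlenk \cite{AASS} proved a bound for all reversible $F$, with $e(F)$ replaced by a constant larger than $1$ that depends only on $n$.

Each of these inequalities loses a factor at every non-Riemannian metric. To our knowledge, it was not known for any $g_0$ of dimension $n\geq 3$ whether $g_0$ is even a local minimum of $\E$.

The choice of volume matters. For the Holmes--Thompson volume, contact transformations give non-Riemannian deformations of $g_0$ with the same entropy and volume \cite{CNV,AASS}, so the equality statement of Theorem \ref{main} is false. We do not consider that normalization.

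\subsection{Stability near locally symmetric metrics}
Theorem \ref{main} is an immediate consequence of the following estimate.

\begin{theo}[Stability]\label{stab}
Let $(M^n,g_0)$ be as in Theorem \ref{main}. There are $N=N(n)$ and $\epsilon,c>0$ with the following property. For every reversible Finsler metric $F$ with $\|F-1\|_{C^N(SM)}<\epsilon$, there are $t>0$ and a $C^N$ diffeomorphism $\phi$ of $M$ such that
\begin{equation}\label{eq:stab}
\log\E(F)-\log\E(g_0)\geq c\,\|t\phi^*F-1\|^2_{L^2(SM)}.
\end{equation}
\end{theo}

A reversible metric near $g_0$ can be written $F_f=(1+f)|v|$, where $f$ is a small function on $SM$ which is \emph{even}, that is, $f(x,-v)=f(x,v)$. Set
$$\Phi(f):=\frac1n\log\frac{\E(F_f)}{\E(g_0)},\qquad \Q(f):=d^2\Phi(0)(f,f).$$
Let $X$ be the geodesic vector field, and let $\Omega_1$ be the space of smooth $1$-forms, viewed as functions on $SM$. The functions $X\psi$ with $\psi\in\Omega_1$ are the infinitesimal pullbacks of $g_0$ by diffeomorphisms. Most of the paper is devoted to showing that $\Q$ is coercive modulo these directions and the constants.

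\begin{theo}[Coercivity]\label{coer}
Let $(M^n,g_0)$ be as in Theorem \ref{main}. There is $c>0$ such that every even $f\in C^\infty(SM)$ with zero mean satisfies
$$\Q(f)\geq c\inf_{\psi\in\Omega_1}\|f-X\psi\|^2_{L^2(SM)}.$$
\end{theo}

\subsection{Finsler metrics near Riemannian ones}
Combining Theorem \ref{main} with the Riemannian theorem gives the following.

\begin{coro}
Let $(M^n,g_0)$ be as in Theorem \ref{main}. Conjecture \ref{conj} holds on a $C^N$-open set of reversible Finsler metrics which contains every Riemannian metric on $M$.
\end{coro}

\begin{proof}
If $g$ is homothetic to $g_0$, apply Theorem \ref{main} at $g$. Otherwise $\E(g)>\E(g_0)$ by \cite{BCG95}. This inequality persists near $g$ because $\E$ is continuous in the $C^0$ topology.
\end{proof}

\subsection{Strategy of the proof}
We follow the scheme by which Humbert \cite{Hum} proved Katok's entropy conjecture near real and complex hyperbolic metrics. It builds on work of Flaminio \cite{Fla}, Guillarmou--Lefeuvre \cite{GL} and Guillarmou--Knieper--Lefeuvre \cite{GKL}. The Hessian at $g_0$ is expressed through the variance of the geodesic flow, it is shown to be coercive transversally to diffeomorphisms, and the Taylor remainder is absorbed by interpolation. As in \cite{Hum}, coercivity comes from raising and lowering operators in the style of Guillemin--Kazhdan \cite{GK}.

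Two new difficulties arise. A Finsler perturbation contains spherical harmonics of every even degree, so the Hessian is not an operator on a finite-rank bundle over $M$. Moreover, its sign is not known in advance: the volume contributes the negative term $-(n+1)\|f\|^2$, which the entropy has to compensate.

We handle both by working along totally geodesic hyperbolic planes. Along each family of planes, the entropy term satisfies a sum-of-squares identity (Lemma \ref{identity}). It is obtained by summing the Guillemin--Kazhdan energy identities with weights $1/k$. These weights were suggested by the Euler class calibration of \cite{BCG91} and by Hurwitz's proof of the isoperimetric inequality; other weighted sums of such identities are used in \cite{PS}. Averaging over all planes cancels the volume term exactly in degrees $0$ and $2$. In higher degrees it leaves a surplus, which we compute with Hahn polynomials (Lemma \ref{spectrum}). The discarded squares then control the remaining components.

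\section{Preliminaries}

All functions are real unless they are Fourier modes or zonal functions. The bracket $\langle\cdot,\cdot\rangle$ denotes the real part of the $L^2$ product. Constants $c,C>0$ depend only on $(M,g_0)$ and may change from line to line.

\subsection{Locally symmetric spaces and analysis on $SM$}
Scale $g_0$ so that its largest sectional curvature is $-1$. Write the universal cover as $\K\HH^d$ and put
$$\beta=\tfrac12\dim_\R\K,\qquad \nu=\tfrac n2,\qquad \alpha=\nu-\beta.$$
Let $\mathcal N\to SM$ be the bundle with fiber $v^\perp$. The Jacobi operator on $\mathcal N$ is $-\Lambda^2$, where $\Lambda$ is symmetric and parallel along geodesics. The eigenvalues of $\Lambda$ are $1$ and $2$, with multiplicities $n_1=2\alpha$ and $n_2=2\beta-1$. The entropy of $g_0$ is $h_0=n_1+2n_2$. The measure of maximal entropy of the geodesic flow $\varphi_t$ is the Liouville probability measure, which we use for all integrals on $SM$.

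We refer to \cite{PSU} for the following facts. Let $\nV$ and $\nH$ be the vertical and horizontal gradients, with values in $\mathcal N$. The field $X$ acts on sections of $\mathcal N$ by covariant differentiation, and
$$[X,\nV]=-\nH,\qquad [X,\nH]=-\Lambda^2\nV.$$
The operator $U:=\nH+\Lambda\nV$ therefore satisfies
\begin{equation}\label{eq:U}
UX=(X+\Lambda)U,\qquad Ue^{-tX}=e^{-t\Lambda}e^{-tX}U.
\end{equation}
On continuous sections, $X+\Lambda$ has the bounded inverse $\int_0^\infty e^{-t\Lambda}e^{-tX}dt$.

A smooth function on $SM$ expands as $u=\sum_{m\geq0}u_m$. Here $u_m$ lies in the space $\Omega_m$ of fiberwise spherical harmonics of degree $m$, on which $\DV=\nV^*\nV$ equals $m(m+n-2)$. One has $X=X_++X_-$ with $X_\pm:\Omega_m\to\Omega_{m\pm1}$. The map $\pi_2^*S(x,v)=S_x(v,v)$ identifies symmetric $2$-tensors with $\Omega_0\oplus\Omega_2$, and the two $L^2$ norms are equivalent. For $\psi\in\Omega_1$ one has $X\psi=\pi_2^*D\psi$, where $D$ is the symmetrized covariant derivative.

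\subsection{The entropy of nearby Finsler metrics}\label{ss:ent}
Transport the geodesic flow of $F_f$ to $SM$ by radial projection. Its generator depends smoothly on $f$, with a loss of two derivatives. For small $f$ the flow is Anosov and the flag curvature is negative, so the topological entropy equals $h(F_f)$ \cite{Eg}. When $f$ has finite regularity, we define $\Phi(f)$ using the topological entropy. We use three standard facts.

\begin{enumerate}
\item[(E1)] For $r$ large, the topological entropy is a $C^3$ function on the open set of $C^r$ Anosov vector fields \cite{KKPW,Con}. Hence there is $N_0$ such that $\Phi$ is $C^3$ near $0$ in the space of even $C^{N_0}$ functions.
\item[(E2)] Let $f$ be smooth. Structural stability gives a $C^2$ curve $s\mapsto\tau_s$ of H\"older functions, with $\tau_0=1$, such that $\int_\gamma\tau_s$ is the length of the closed $F_{sf}$-geodesic continuing the closed orbit $\gamma$. Moreover $\Pr(-h(F_{sf})\tau_s)=0$, where $\Pr$ is the pressure for $\varphi_t$ \cite{KKPW,Pol}.
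\item[(E3)] The pressure is analytic on H\"older functions. At a constant, its derivative in the direction $\chi$ is $\int\chi$. If $\int\chi=0$, its second derivative is
$$\Var(\chi)=\lim_{T\to\infty}\frac1T\Big\|\int_0^T\chi\circ\varphi_t\,dt\Big\|^2,$$
which depends only on the cohomology class of $\chi$ \cite{PP,Pol}.
\end{enumerate}

\subsection{A slice for Finsler metrics}
We recall Ebin's slice lemma in the form of \cite[Lemma 2.4]{GKL}. Let $k\geq2$ and $0<\eta<1$. If $g$ is close to $g_0$ in $C^{k,\eta}$, there is a $C^{k+1,\eta}$ diffeomorphism $\phi$ with $D^*(\phi^*g)=0$, and $\phi$ tends to the identity in $C^{k+1}$ as $g$ tends to $g_0$.

\begin{lemm}\label{slice}
Let $N\geq3$ and $\epsilon'>0$. If $F$ is reversible and close enough to $g_0$ in $C^N$, there are $t>0$ and a $C^N$ diffeomorphism $\phi$ such that $t\phi^*F=F_f$, where
$$\int f=0,\qquad\|f\|_{C^{N-1}}<\epsilon',\qquad\|f\|\leq C\inf_{\psi\in\Omega_1}\|f-X\psi\|.$$
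\end{lemm}

\begin{proof}
The Binet--Legendre metric $g_F$ of \cite{MT} is the Riemannian metric whose dual is
$$g_F^*(\zeta,\zeta)=\frac{n+2}{|B_x|}\int_{B_x}\zeta(w)^2dw=n\,\frac{\int_{S_xM}\zeta(v)^2F^{-n-2}\,dv}{\int_{S_xM}F^{-n}\,dv},$$
where $B_x$ is the unit ball of $F$. This construction commutes with diffeomorphisms and rescalings, and it fixes Riemannian metrics.

Apply Ebin's lemma to $g_F$ with $k=N-1$, and then rescale so that $f$ has zero mean. The first two assertions follow. The tensor $S':=\frac12(g_{F_f}-g_0)$ is divergence-free.

Write $f_0+f_2=\pi_2^*S$. By the displayed formula, the linearization of $f\mapsto g_{F_f}$ at $0$ depends only on $S$. Test it on Riemannian metrics to see that it equals $2S$. Thus $|S-S'|\leq C\int_{S_xM}f^2dv$ pointwise, and $\|S-S'\|\leq C\|f\|_\infty\|f\|$. Since $S'\perp D\psi$, we have $\|S\|\leq\|S-D\psi\|+2\|S-S'\|$. The components of $f$ and $f-X\psi$ of degree at least $4$ agree, so
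$$\|f\|\leq C\|f-X\psi\|+C\|f\|_\infty\|f\|.$$
The last term is absorbed when $F$ is close to $g_0$.
\end{proof}

\subsection{Raising and lowering operators along hyperbolic planes}\label{ss:planes}
Let $G$ be the identity component of the isometry group of $\K\HH^d$. In this subsection and in Section \ref{sec:coer} we assume $M=\Gamma\backslash G/K$ with $\Gamma\subset G$. This is harmless, because Proposition \ref{static} descends from a finite cover.

For $\lambda\in\{1,2\}$ with $n_\lambda>0$, let
$$\F_\lambda=\{(x,v,e):(x,v)\in SM,\ e\perp v,\ |e|=1,\ \Lambda e=\lambda e\}.$$
We give $\F_\lambda$ its natural measure, scaled to have total mass $n_\lambda$. A subscript $\lambda$ indicates the corresponding $L^2$ structure. Each pair $(v,e)$ in $\F_\lambda$ spans the tangent plane of a totally geodesic surface of curvature $-\lambda^2$.

Let $X$ and $H$ generate parallel transport along the geodesics in the directions $v$ and $e$. Let $V$ generate the rotation of $v$ towards $e$ in their plane. These vector fields on $\F_\lambda$ satisfy
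\begin{equation}\label{eq:brackets}
[V,X]=H,\qquad[V,H]=-X,\qquad[X,H]=-\lambda^2V.
\end{equation}
Each component of $\F_\lambda$ is the quotient of $\Gamma\backslash G$ by a compact group. The fields $X,H,V$ come from a subalgebra $\mathfrak{sl}_2(\R)$ of the Lie algebra of $G$, so they preserve the measure.

A function $u$ on $SM$ lifts to $\F_\lambda$. Then $Vu$ and $Hu$ are the components of $\nV u$ and $\nH u$ along $e$. By our choice of total mass, sections $Y,Y'$ of $\mathcal N$ satisfy
\begin{equation}\label{eq:sum}
\langle Y,Y'\rangle=\sum_\lambda\big\langle g_0(Y,e),g_0(Y',e)\big\rangle_\lambda.
\end{equation}

Write $u=\sum_{k\in\mathbb Z}u_{[k]}$ for the Fourier expansion on $\F_\lambda$, with $Vu_{[k]}=iku_{[k]}$, and put $Pu=u_{[0]}$. As in \cite{GK}, let $\eta_\pm=\frac12(X\mp iH)$. By \eqref{eq:brackets}, $\eta_\pm$ shifts the mode by $\pm1$, one has $\eta_+^*=-\eta_-$, and
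\begin{equation}\label{eq:GK}
\|\eta_+u_{[k]}\|_\lambda^2-\|\eta_-u_{[k]}\|_\lambda^2=\frac{k\lambda^2}2\|u_{[k]}\|_\lambda^2.
\end{equation}

\begin{lemm}\label{poincare}
If $u\in C^\infty(SM)$ has zero mean, then $\|Pu\|_\lambda\leq C\|XPu\|_\lambda$.
\end{lemm}

\begin{proof}
On each component of $\F_\lambda$, the function $Pu$ has zero mean, $VPu=0$, and $\|HPu\|=\|XPu\|$. If the inequality failed, $L^2_0(\Gamma\backslash G)$ would have almost invariant vectors for a closed subgroup $L\subset G$ locally isomorphic to $\mathrm{SL}_2(\R)$.

Since $\Gamma$ is cocompact, this representation has no almost invariant vectors for $G$. For a connected noncompact simple Lie group with finite center, every such representation has a tensor power weakly contained in the regular representation \cite{Cow,Sha}. The same then holds after restriction to $L$. Almost invariant vectors pass to tensor powers, so $L$ would be amenable, a contradiction.
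\end{proof}

\section{Proof of the main theorem}

\subsection{Computing the Hessian}
For $u,f\in C^\infty(SM)$, define
\begin{equation}\label{eq:B}
\mathcal B(u,f)=\|\nV f-Uu\|^2+2h_0\langle u,f\rangle-(n+1)\|f\|^2+2n\|f_0\|^2.
\end{equation}

\begin{prop}[Hessian]\label{hess}
One has $d\Phi(0)=0$. Let $f$ be smooth and even with zero mean, and put $p=(X+\Lambda)^{-1}(X\nV f-\nH f)$. Then
\begin{equation}\label{eq:hess}
\Q(f)=\|p\|^2+h_0\Var(f)-(n+1)\|f\|^2+2n\|f_0\|^2.
\end{equation}
Moreover, there are smooth functions $u^T$ with zero mean such that $\|f-Xu^T\|\to0$ and $\mathcal B(u^T,f)\to\Q(f)$ as $T\to\infty$.
\end{prop}

\begin{proof}
\textbf{Lengths.} Let $f$ be any smooth even function and put $\kappa=X\nV f-\nH f$. The $F_{sf}$-length of a loop $c$ is $\ell(c)+sJ(c)$, where $\ell$ is the $g_0$-length and $J(c)=\int f(\dot c/|\dot c|)|\dot c|\,dt$. At a closed $g_0$-geodesic $\gamma$, for a normal field $W$,
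$$dJ(W)=\int_\gamma g_0(\nH f,W)+g_0(\nV f,\dot W)=-\int_\gamma g_0(\kappa,W).$$
The geodesic $\gamma$ is nondegenerate. It therefore continues to a smooth family $\gamma_s$ of closed $F_{sf}$-geodesics, which we write as normal graphs over $\gamma$. Let $Z$ be the variation field and $L(s)$ the $F_{sf}$-length of $\gamma_s$.

Differentiating the equation $d\ell+s\,dJ=0$ gives $-\ddot Z+\Lambda^2Z=\kappa$. Hence $\Lambda Z-\dot Z$ is the unique periodic solution of $\dot p+\Lambda p=\kappa$ along $\gamma$. Since $L'(s)=J(\gamma_s)$, we obtain $L'(0)=\int_\gamma f$ and
$$L''(0)=-\int_\gamma g_0(\kappa,Z)=-\int_\gamma\big(|\dot Z|^2+|\Lambda Z|^2\big)=-\int_\gamma|p|^2.$$

\textbf{Entropy.} Primes now denote derivatives at $s=0$. By (E2) and the Liv\v sic theorem, $\tau'$ is cohomologous to $f$. The continuous function $\tau''+|p|^2$ integrates to zero on every closed orbit. Periodic measures are dense among invariant measures \cite{Sig}, so $\int\tau''=-\|p\|^2$.

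Differentiate $\Pr(-h\tau_s)=0$ using (E3). This gives $h'=-h_0\int f$. When $\int f=0$, differentiating again gives
$$h''/h_0=h_0\Var(f)+\|p\|^2.$$

\textbf{Volume.} The density in \eqref{eq:vol} for $F_{sf}$ is
$$1+nsf_0+s^2\Big(n^2f_0^2-\frac{n(n+1)}2\int_{S_xM}f^2dv\Big)+O(s^3).$$
The first variations of entropy and volume cancel in $\Phi$, so $d\Phi(0)=0$. The second variations give \eqref{eq:hess}.

\textbf{Approximation.} Assume $\int f=0$ and put
$$u^T=\int_0^T\Big(1-\frac tT\Big)f\circ\varphi_{-t}\,dt,\qquad r^T=f-Xu^T=\frac1T\int_0^Tf\circ\varphi_{-t}\,dt.$$
Then $2\langle u^T,f\rangle=T\|r^T\|^2\to\Var(f)$, and in particular $\|r^T\|\to0$. By \eqref{eq:U}, $\|Ur^T\|_\infty=O(1/T)$ and
$$(X+\Lambda)(\nV f-Uu^T)=\kappa+Ur^T.$$
Thus $\nV f-Uu^T\to p$ uniformly, and $\mathcal B(u^T,f)\to\Q(f)$.
\end{proof}

\subsection{Stability estimate}
We now deduce Theorem \ref{stab} from Theorem \ref{coer}, which is proved in Section \ref{sec:coer}.

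\begin{proof}[Proof of Theorem \ref{stab}]
Take $N=3(N_0+n)+1$, and let $t,\phi,f$ be given by Lemma \ref{slice}. The functional $\E$ takes the same value at $F$ and $F_f$. By density, Theorem \ref{coer} holds for even $C^{N_0}$ functions with zero mean. Together with Lemma \ref{slice}, it gives $\Q(f)\geq c\|f\|^2$. By (E1) and Taylor's formula,
$$\Phi(f)\geq\tfrac c2\|f\|^2-C\|f\|^3_{C^{N_0}}.$$
Since $\dim SM=2n-1$, Sobolev embedding and interpolation give
$$\|f\|_{C^{N_0}}^3\leq C\|f\|^3_{H^{N_0+n}}\leq C\|f\|^2\,\|f\|_{H^{3(N_0+n)}}\leq C\epsilon'\|f\|^2.$$
For small $\epsilon'$ we get $\Phi(f)\geq\frac c4\|f\|^2$, which is \eqref{eq:stab}.
\end{proof}

\section{Coercivity of the Hessian}\label{sec:coer}

Theorem \ref{coer} follows by applying the next proposition to $u=u^T$ and letting $T\to\infty$.

\begin{prop}\label{static}
Suppose that $M$ is covered by one of the spaces \eqref{eq:list}. Let $u,f\in C^\infty(SM)$, with $\int u=0$ and $f$ even, and put $r=f-Xu$. Then
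$$c\,\|f-Xu_1\|^2\leq\mathcal B(u,f)+C\|r\|\big(\|r\|+\|f\|\big).$$
\end{prop}

\subsection{An identity along hyperbolic planes}
Fix $\lambda$. In this subsection all norms are taken on $\F_\lambda$. Put
$$\xi=Xu,\qquad q=Hu+\lambda Vu,\qquad y=\xi-\lambda u-Vq,$$
$$a_k=\eta_+u_{[k-1]},\qquad b_k=\eta_-u_{[k+1]},\qquad w_k=\lambda u_{[k]}.$$
The Fourier modes of these functions are
\begin{equation}\label{eq:modes}
\begin{gathered}
\xi_{[k]}=a_k+b_k,\qquad q_{[k]}=i(a_k-b_k+kw_k),\\
y_{[k]}=(k+1)a_k-(k-1)b_k+(k^2-1)w_k.
\end{gathered}
\end{equation}

\begin{lemm}\label{identity}
One has
$$\|q\|^2+\|P\xi\|^2+2\langle P\xi,w_0\rangle+4\langle a_1,\xi_{[1]}\rangle=6\|a_1\|^2+\sum_{|k|\geq2}\frac{\|y_{[k]}\|^2}{k^2-1}.$$
\end{lemm}

\begin{proof}
For $k\geq2$, expanding the squares in \eqref{eq:modes} gives
$$\frac{\|y_{[k]}\|^2}{k^2-1}-\|q_{[k]}\|^2=\frac{2\|a_k\|^2}{k-1}-\frac{2\|b_k\|^2}{k+1}-\|w_k\|^2+2\langle\xi_{[k]},w_k\rangle.$$
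By \eqref{eq:GK}, $\frac2j(\|a_{j+1}\|^2-\|b_{j-1}\|^2)=\|w_j\|^2$ for $j\geq1$. The first three terms on the right, summed over $k\geq2$, therefore give $\|w_1\|^2+2\|b_0\|^2+\|b_1\|^2$. All series converge because $u$ is smooth.

Since $u$ is real, the modes $k$ and $-k$ contribute equally. Also $\langle Xu,u\rangle=0$. Hence
\begin{align*}
\sum_{|k|\geq2}\Big(\frac{\|y_{[k]}\|^2}{k^2-1}-\|q_{[k]}\|^2\Big)={}&2\|w_1\|^2+4\|b_0\|^2+2\|b_1\|^2\\
&-2\langle P\xi,w_0\rangle-4\langle\xi_{[1]},w_1\rangle.
\end{align*}
Now subtract $\|q_{[0]}\|^2+2\|q_{[1]}\|^2$. From $a_0=\overline{b_0}$ we get $4\|b_0\|^2=\|P\xi\|^2+\|q_{[0]}\|^2$. The result is
$$\sum_{|k|\geq2}\frac{\|y_{[k]}\|^2}{k^2-1}-\|q\|^2=\|P\xi\|^2-2\langle P\xi,w_0\rangle-2\|a_1\|^2+4\langle a_1,b_1\rangle-8\langle a_1,w_1\rangle.$$
To conclude, substitute $\langle a_1,w_1\rangle=-\langle w_0,b_0\rangle=-\frac12\langle P\xi,w_0\rangle$ and $b_1=\xi_{[1]}-a_1$.
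\end{proof}

\begin{lemm}\label{plane}
Let $u,f,r$ be as in Proposition \ref{static}, and put $z=y_{[2]}-3f_{[2]}$. Then
\begin{align*}
\|Vf-q\|^2+2\lambda\langle u,f\rangle\geq{}&3\|f\|^2-4\|Pf\|^2\\
&+\|XPu\|^2+\tfrac23\|z\|^2-C\|r\|\big(\|r\|+\|f\|\big).
\end{align*}
\end{lemm}

\begin{proof}
Since $f$ is even, it has only even Fourier modes. Put $f'=f-Pf$. For $|k|\geq 2$,
$$\frac{\|y_{[k]}\|^2}{k^2-1}=\frac{\|y_{[k]}-(k^2-1)f_{[k]}\|^2}{k^2-1}+2\langle y_{[k]},f_{[k]}\rangle-(k^2-1)\|f_{[k]}\|^2.$$
Sum over $k$, keeping the first term only for $k=\pm2$. This bounds the series in Lemma \ref{identity} from below by
$$\tfrac23\|z\|^2+2\langle\xi-\lambda u,f'\rangle+2\langle q,Vf\rangle-\|Vf\|^2+\|f'\|^2.$$
Insert this in Lemma \ref{identity}, and use $\xi=f-r$ and $\xi_{[1]}=-r_{[1]}$. We obtain
\begin{align*}
\|Vf-q\|^2+2\lambda\langle u,f\rangle\geq{}&3\|f'\|^2-\|Pf\|^2+6\|a_1\|^2+\tfrac23\|z\|^2\\
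&-2\langle r,f'\rangle+2\langle Pr,Pf\rangle-\|Pr\|^2\\
&+2\lambda\langle Pu,Pr\rangle+4\langle a_1,r_{[1]}\rangle.
\end{align*}
We have $\|XPu\|^2=2\|a_1\|^2$. By Lemma \ref{poincare}, the last line is at least $-4\|a_1\|^2-C\|r\|^2$. The claim follows.
\end{proof}

\subsection{Averaging over the planes}
Define a self-adjoint operator $\PP$ on $L^2(SM)$ by
$$\langle\PP f,f\rangle=\sum_\lambda\|Pf\|^2_\lambda.$$
Explicitly, $\PP f(x,v)$ is the sum over $\lambda$ of $n_\lambda$ times the mean of $f(x,v\cos t+e\sin t)$. The mean is taken over $t$ and over unit vectors $e$ with $\Lambda e=\lambda e$.

Define a subspace $W\subset\Omega_4$ as follows. For quotients of $\C\HH^3$, it consists of the elements invariant under $v\mapsto e^{it}v$. For all other spaces in \eqref{eq:list}, $W=0$.

\begin{lemm}\label{spectrum}
The operator $\PP$ equals $n-1$ on $\Omega_0$ and $\frac{n-2}2$ on $\Omega_2\oplus W$. There is $\delta>0$ such that $\PP\leq\frac{n-2}2-\delta$ on the even functions orthogonal to $\Omega_0\oplus\Omega_2\oplus W$.
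\end{lemm}

\begin{proof}
The claim on $\Omega_0$ is clear. For $T\in\Omega_2$ we have $PT=\frac12(T(v)+T(e))$. The trace of $T$ on $v^\perp$ is $-T(v)$, so $\PP T=\frac{n-2}2T=(\nu-1)T$.

\textbf{The eigenvalues.} The operator $\PP$ acts fiberwise and commutes with the isotropy group $K$. We use the decomposition of $L^2(S_xM)$ under $K$ from \cite[Theorem 3.1]{JW}. It is multiplicity free. The components of even degree $m$ are labelled by pairs $(k,l)$ of nonnegative integers with $m=2k+l$. If $\K=\R$, only $l=0$ occurs. If $\K=\C$ and $l>0$, two conjugate components carry the same label.

Fix $v_0\in S_xM$. After Pfaff's transformation, the zonal function of a component is
$$\chi_l(\omega)\cos^l\theta\;{}_2F_1(-k,\,k+l+\nu-1;\,\alpha;\,\sin^2\theta).$$
Here $\cos\theta$ and $\omega$ are the modulus and the argument of the $\K$-valued Hermitian product of $v$ and $v_0$. The factor $\chi_l(\omega)$ equals $1$, $e^{\pm il\omega}$ or $\frac{\sin(l+1)\omega}{(l+1)\sin\omega}$ for $\K=\R,\C,\Hq$ respectively.

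The zonal function equals $1$ at $v_0$. The eigenvalue of $\PP$ is therefore found by applying $\PP$ to it and evaluating at $v_0$. On the circles with $\lambda=1$ the Hermitian product is real, and on those with $\lambda=2$ one has $\theta=0$.

Let $c_l$ be the mean of $\cos^l t$ and $\bar\chi_l$ the mean of $\chi_l$. The mean of $\cos^lt\,\sin^{2j}t$ is $c_l(\frac12)_j/(\frac l2+1)_j$. The eigenvalue is thus
\begin{equation}\label{eq:eig}
2\alpha c_lQ_k+(2\beta-1)\bar\chi_l,\qquad Q_k:={}_3F_2\Big(\begin{matrix}-k,\ k+l+\nu-1,\ \frac12\\ \alpha,\ \frac l2+1\end{matrix};1\Big).
\end{equation}
We have $c_0=\bar\chi_0=1$, $c_2=\frac12$, and $c_l\leq\frac38$ for $l\geq4$. For $l\geq2$, the mean $\bar\chi_l$ is $0$ if $\K=\C$ and $\frac1{l+1}$ if $\K=\Hq$. In both cases $(2\beta-1)\bar\chi_l\leq\beta-1$.

\textbf{A recurrence.} Fix $l$ and put $\sigma=l+\nu-2$. The $Q_k$ are values of Hahn polynomials. Their three-term recurrence \cite[Section 9.5]{KLS} is an identity of rational functions of the parameters. For $k\geq1$ it reads
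$$A_kQ_{k+1}=\big(A_k-C_k-\tfrac12\big)Q_k+C_kQ_{k-1},$$
where
$$A_k=\frac{(k+\sigma+1)(k+\alpha)(k+\frac l2+1)}{(2k+\sigma+1)(2k+\sigma+2)},\qquad C_k=\frac{k(k+\sigma-\frac l2)(k+l+\beta-1)}{(2k+\sigma)(2k+\sigma+1)}.$$
Both coefficients are positive, and
$$4(A_k-C_k)=l+2+(\alpha-\beta-l)(1-\vartheta),\qquad\vartheta=\frac{\sigma(\nu-2)}{(2k+\sigma)(2k+\sigma+2)}\in[0,1].$$
Since $\alpha>\beta$, this gives $A_k-C_k\geq\frac12$. Also $Q_0=1$ and $Q_1=1-\frac{l+\nu}{\alpha(l+2)}\in(0,1)$. By induction,
\begin{equation}\label{eq:max}
0\leq Q_{k+1}\leq\Big(1-\frac1{2A_k}\Big)\max(Q_k,Q_{k-1}),\qquad k\geq1.
\end{equation}

\textbf{Conclusion.} Let $m\geq4$. We compare \eqref{eq:eig} with $\nu-1=\alpha+\beta-1$.

If $l\geq4$, then $Q_k\leq1$, and the eigenvalue is at most $\frac34\alpha+\beta-1$.

If $l=2$, then $k\geq1$. By \eqref{eq:max}, the eigenvalue is at most $\alpha\max(Q_1,Q_2)+\beta-1$, and $\max(Q_1,Q_2)<1$.

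If $l=0$, then $k\geq2$ and $Q_1=\frac{\alpha-\beta}{2\alpha}$. The eigenvalue equals $\nu-1-2\alpha(Q_1-Q_k)$. A direct computation gives
\begin{equation}\label{eq:crit}
Q_1-Q_2=\frac{(\nu+2)(\alpha-3\beta+1)}{8\alpha(\alpha+1)}.
\end{equation}
This is positive for every space in \eqref{eq:list} except $\C\HH^3$. In those cases \eqref{eq:max} gives $\sup_{k\geq2}Q_k=\max(Q_2,Q_3)<Q_1$. For $\C\HH^3$, \eqref{eq:crit} vanishes, and the component $(k,l)=(2,0)$ is $W$. Then \eqref{eq:max} gives $\sup_{k\geq3}Q_k=\max(Q_3,Q_4)<Q_1$.
\end{proof}

\begin{rem}\label{rem:four}
For the four spaces missing from \eqref{eq:list}, one has $\alpha-3\beta+1<0$. The averaged inequality below then has a negative coefficient in degree $4$, so our argument does not determine the sign of $\Q$.
\end{rem}

\subsection{Proof of Proposition \ref{static} when $W=0$}
The computations in this subsection hold for every space in \eqref{eq:list}. Write
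$$f=f_0+f_2+f_W+f_*,$$
where $f_W$ is the orthogonal projection of $f$ onto $W$. Sum Lemma \ref{plane} over $\lambda$, using \eqref{eq:sum}, $\sum n_\lambda=n-1$ and $\sum\lambda n_\lambda=h_0$. This gives
\begin{align*}
\mathcal B(u,f)\geq{}&(2n-4)\|f\|^2-4\langle\PP f,f\rangle+2n\|f_0\|^2\\
&+\sum_\lambda\big(\|XPu\|_\lambda^2+\tfrac23\|z\|_\lambda^2\big)-C\|r\|\big(\|r\|+\|f\|\big).
\end{align*}
By Lemma \ref{spectrum}, the components $f_0$, $f_2$ and $f_W$ contribute zero to the first line on the right. That line is therefore at least $4\delta\|f_*\|^2$.

Put $\mathcal R=\mathcal B(u,f)+C_0\|r\|(\|r\|+\|f\|)$, with $C_0$ a large constant. Call a function \emph{controlled} if its $L^2$ norm is at most $C\mathcal R^{1/2}$. We have shown that
$$r,\quad f_*,\quad XPu,\quad z$$
are controlled. By Lemma \ref{poincare}, so is $Pu$. We must show that $f-Xu_1$ is controlled.

Let $B=X_-u_3\in\Omega_2$. Projecting $f=Xu+r$ onto $\Omega_0\oplus\Omega_2$ gives
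\begin{equation}\label{eq:dec}
f-Xu_1=f_W+f_*+B+r_0+r_2.
\end{equation}
We claim that $B$ is controlled. Let $T\in\Omega_2$. On $\F_\lambda$ put $T'=T-PT$, which has only the modes $\pm2$. By the definition of $y$ and the identity $V^2T=-4T'$,
\begin{equation}\label{eq:test}
\langle z+\bar z,T'\rangle_\lambda=\langle Xu-3f,T'\rangle_\lambda+\langle Hu,VT\rangle_\lambda+3\lambda\langle u,T'\rangle_\lambda.
\end{equation}
We sum over $\lambda$ and treat the three terms on the right in turn.

For the first term, $(n-1-\PP)T=\frac n2T$. Hence
$$\sum_\lambda\langle Xu-3f,T'\rangle_\lambda=\frac n2\langle Xu-3f,T\rangle=-n\langle X_+u_1+B,T\rangle-\frac{3n}2\langle r,T\rangle.$$

For the second term, \eqref{eq:brackets} gives $-2VH=[X,V^2]+X$. With \eqref{eq:sum}, this yields
\begin{align*}
\sum_\lambda\langle Hu,VT\rangle_\lambda&=\tfrac12\big\langle(\DV X-X\DV+(n-1)X)u,T\big\rangle\\
&=\langle nX_+u_1-2B,T\rangle.
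\end{align*}
Here we used that $\DV$ equals $n-1$, $2n$ and $3(n+1)$ in degrees $1$, $2$ and $3$.

For the third term, note that
$$\langle u,T'\rangle_\lambda=n_\lambda\langle u,T\rangle-\langle Pu,PT\rangle_\lambda,\qquad\frac{n-2}2\langle u,T\rangle=\sum_\lambda\langle Pu,PT\rangle_\lambda.$$
Since $n\geq3$ and $Pu$ is controlled, $|\langle u,T'\rangle_\lambda|\leq C\mathcal R^{1/2}\|T\|$.

The terms in $X_+u_1$ cancel, and \eqref{eq:test} gives
$$(n+2)|\langle B,T\rangle|\leq C\mathcal R^{1/2}\|T\|.$$
Taking $T=B$ proves the claim. By \eqref{eq:dec}, $f-Xu_1-f_W$ is controlled. This proves Proposition \ref{static} when $W=0$.\qed

\subsection{Quotients of $\C\HH^3$}
It remains to control $f_W$. We work on $\F_2$, where $Vf_W=0$. Put $\tilde u=u-u_1$ and $\tilde a=\eta_+\tilde u_{[1]}$. By the previous subsection, $X\tilde u-f_W$ is controlled.

The function $u_1$ has only the modes $\pm1$. Hence $(X\tilde u)_{[2]}=\tilde a+b_2$, and this function is controlled. By \eqref{eq:modes}, $z=3w_2-4b_2-3r_{[2]}$. It follows that $4\tilde a+3w_2$ is controlled.

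Next, $b_1=-r_{[1]}-a_1$ is controlled, and $\langle\tilde a,w_2\rangle=-2\langle\tilde u_{[1]},b_1\rangle$. Equation \eqref{eq:GK} gives
\begin{equation}\label{eq:last}
\|\tilde a\|^2=\|\eta_-\tilde u_{[1]}\|^2+2\|\tilde u_{[1]}\|^2.
\end{equation}
Therefore
$$4\|\tilde a\|^2=\langle4\tilde a+3w_2,\tilde a\rangle+6\langle\tilde u_{[1]},b_1\rangle\leq C\mathcal R^{1/2}\|\tilde a\|,$$
so $\tilde a$ is controlled. By \eqref{eq:last}, $PX\tilde u=2\operatorname{Re}\eta_-\tilde u_{[1]}$ is controlled as well. Finally,
$$f_W=PX\tilde u-P(X\tilde u-f_W)$$
is controlled. This completes the proof of Proposition \ref{static}, and with it the proofs of Theorems \ref{coer}, \ref{stab} and \ref{main}.\qed

\end{document}
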